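\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\ov}{\operatorname{ov}}
\newcommand{\dis}{\operatorname{dis}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hp}{(\mathrm{H}_p)}
\newcommand{\Dp}{(\mathrm{D}_p)}
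\newcommand{\TX}{(\mathrm{T}_X)}
\newcommand{\FX}{(\mathrm{F}_X)}

\begin{document}

\begin{center}
{\LARGE\bf Lie groups without higher rank factors act\\[1mm] properly on uniformly convex spaces}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
We prove that a connected Lie group admits a proper affine isometric action on a uniformly convex Banach space if and only if all its simple Levi factors have real rank at most one. This is deduced from a permanence theorem: such an action exists for every group that is obtained from a group with the Haagerup property by finitely many extensions with hyperbolic or countable amenable quotients.
\end{abstract}

\section*{Introduction}

Which connected Lie groups act properly by affine isometries on a uniformly convex Banach space? For simple groups with finite center, this is decided by the real rank: groups of rank one do \cite{CTV08} and groups of higher rank do not \cite{LS23}. We answer the question for all connected Lie groups, by showing that a Levi factor of higher rank is the only obstruction. The way in which the Levi factors act on the radical plays no role. The main point is a general result on group extensions, which also provides proper actions for all iterated extensions of hyperbolic groups.

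All groups are locally compact and second countable. A \emph{representation} is a strongly continuous linear isometric representation on a complex Banach space. An \emph{action} on a Banach space $X$ is a continuous action by affine isometries. It is \emph{proper} if $\|g \cdot 0\| \to \infty$ as $g \to \infty$. Following \cite{BFGM07}, a group $G$ has
\begin{itemize}
\item property $\FX$ if every action of $G$ on $X$ has a fixed point;
\item property $\TX$ if for every representation of $G$ on $X$, the quotient of $X$ by the invariant vectors has no almost invariant unit vectors.
\end{itemize}

For Hilbert spaces, the question above asks for the connected Lie groups with the Haagerup property. By \cite[Chapter 4]{CCJJV01}, these are the groups that are locally isomorphic to a \emph{direct} product of an amenable group and copies of $\SO(n,1)$ and $\SU(n,1)$. Semidirect products like $\R^{n+1} \rtimes \SO_0(n,1)$, $n \geq 2$, or $\R^2 \rtimes \SL(2,\R)$ are excluded by the relative property (T). That property is quite robust. It persists for representations on $\rL^p$-spaces \cite[Lemma 5.4]{BFGM07} and for uniformly bounded representations on Hilbert spaces \cite{DV26}.

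For uniformly convex spaces, Yu \cite{Yu05} constructed proper actions of hyperbolic groups on $\ell^p$, and Cornulier, Tessera and Valette \cite{CTV08} constructed proper actions of rank one simple groups on $\rL^p$. See \cite[Section 8]{MS23} for actions of semisimple groups on $\rL^p$ and \cite{CD18} for a permanence result for relatively hyperbolic groups. In the opposite direction, de Laat and de la Salle, extending work of Oppenheim \cite{Op22}, proved the following in \cite[Theorem B]{LS23}: \emph{a connected simple Lie group with finite center and real rank at least two, as well as each of its lattices, has $\FX$ for every uniformly convex $X$.} These results leave open the case of rank one factors that act non-trivially on the radical.

Neither proper actions nor almost invariant vectors are easy to carry through a group extension, so we keep track of more structure. Let $1 < p < \infty$. For $f,f' \in \rL^p(\Omega)$, define the \emph{overlap} $\ov(f,f') = \|\min(|f|,|f'|)\|_p$ and note that
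\begin{equation}\label{eq.ov}
\|f\|_p \leq \|f-f'\|_p + \ov(f,f') \; .
\end{equation}
We denote by $\C[G]$ the space of finitely supported functions on $G$, on which $G$ acts by left translation. Any map $\varphi$ from $G$ to a vector space is extended linearly: $\varphi(x) = \sum_a x(a) \varphi(a)$ for $x \in \C[G]$.

\begin{definition}\label{def.data}
A \emph{$p$-datum} for $G$ consists of a representation $\pi$ on a space $E$, a vector $\xi \in E$ and a linear contraction $T : E \to \rL^p(\Omega)$, with $\Omega$ a $\sigma$-finite measure space, such that the functions $\zeta(a) = T\pi(a)\xi$ satisfy $\|\zeta(a)\|_p \geq 1$ for all $a \in G$. We call the datum
\begin{itemize}
\item \emph{separating} if for every $\eta > 0$, there is a compact set $C \subset G$ such that $\ov(\zeta(a),\zeta(b)) \leq \eta$ whenever $a^{-1}b \notin C$;
\item \emph{dominated} if $G$ is countable and there is a constant $L$ such that $\|\pi(x)\xi\| \leq L \|x\|_p$ for all $x \in \C[G]$.
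\end{itemize}
A sequence of $p$-data is \emph{almost invariant} if the spaces $E_n$ are uniformly convex with a common modulus of convexity, $\sup_n \|\xi_n\| < \infty$ and $\|\pi_n(g)\xi_n - \xi_n\| \to 0$ uniformly on compact sets. We say that $G$ has property $\Hp$, resp.\ $\Dp$, if it admits an almost invariant sequence of separating, resp.\ dominated, $p$-data.
\end{definition}

In property $\Dp$, the constant $L$ may depend on $n$. The modulus of convexity may not, and controlling it is the main difficulty. By a \emph{modulus} for $X$ we mean a function $\mu : (0,2] \to (0,1]$ such that $\|v+w\|/2 \leq 1-\mu(t)$ whenever $\|v\|,\|w\| \leq 1$ and $\|v-w\| \geq t$. Applied to spaces with modulus $\mu$, each of the following constructions gives a space with a modulus that depends only on $\mu$ and on the constants $p$ and $C$.
\begin{itemize}
\item Closed subspaces, quotients and ultrapowers.
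\item $\ell^p$-direct sums and the spaces $\rL^p(\Omega;X)$, see \cite{Da41}.
\item The complex interpolation space $[X,X']_{1/2}$, where $X'$ is arbitrary, see \cite{CR82}.
\item The norm $\sup_g \|g v\|$, where $g$ runs over a group of operators of norm at most $C$, see the proof of \cite[Proposition 2.3]{BFGM07}.
\end{itemize}

\section*{Proper actions of iterated extensions and of Lie groups}

Recall that a countable group $Q$ has \emph{property A} if for every finite $B \subset Q$ and $\eta > 0$, there are a finite set $D \subset Q$ and non-negative unit vectors $\alpha_z \in \ell^p(Q)$, $z \in Q$, such that $\alpha_z$ is supported in $zD$ and $\|\alpha_z - \alpha_{z'}\|_p \leq \eta$ whenever $z^{-1}z' \in B$. This does not depend on $p \in [1,\infty)$. It holds for amenable groups and for subgroups of hyperbolic groups, see \cite[Chapter 5]{BO08}.

The following two propositions are proved in the next two sections.

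\begin{proposition}\label{prop.ext}
Let $N$ be an open normal subgroup of $G$. If $N$ has $\Hp$ and $G/N$ has both property A and $\Dp$, then $G$ has $\Hp$.
\end{proposition}

\begin{proposition}\label{prop.hyp}
Every non-elementary hyperbolic group has $\Dp$ for all $p > 1$ close enough to $1$.
\end{proposition}

\begin{theorem}\label{thm.ext}
Let $H_0 \lhd H_1 \lhd \cdots \lhd H_k = H$ be a chain of open subgroups of $H$. Assume that $H_0$ has the Haagerup property and that every $H_i/H_{i-1}$ is amenable or embeds into a hyperbolic group.
\begin{enumerate}
\item The group $H$ has $\Hp$ for all $p>1$ close enough to $1$.
\item Let $G$ contain $H$ as a closed subgroup such that $G/H$ is compact and carries an invariant probability measure. Then $G$ acts properly on a uniformly convex space $X$. If $G$ is non-compact, $X$ can be chosen such that $G$ does not have $\TX$.
\end{enumerate}
In particular, $H$ itself acts properly on a uniformly convex space.
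\end{theorem}

\begin{proof}
1.\ We first check that $H_0$ has $\Hp$ for every $p$, using the nonsingular Gaussian construction, cf.\ \cite{AIM21,MS23}. Let $\beta$ be the orbit map of $0$ for a proper action of $H_0$ on a separable real Hilbert space. Let $v \mapsto W(v)$ be the standard Gaussian process on that space, and define the unit vectors
$$\zeta(a) = \exp\Bigl( \tfrac{1}{p} W(\beta(a)) - \tfrac{1}{2p} \|\beta(a)\|^2 \Bigr) \in \rL^p \; .$$
By the Cameron--Martin formula, $\|\zeta(gx)\|_p = \|\zeta(x)\|_p$ for all $g \in H_0$ and $x \in \C[H_0]$. Also, $\|\zeta(a)-\zeta(e)\|_p \to 0$ as $\|\beta(a)\| \to 0$. So $\pi(g)\zeta(a) = \zeta(ga)$ defines a representation on the closed linear span $E$ of the $\zeta(a)$. Take $\xi = \zeta(e)$ and let $T$ be the inclusion. This datum is separating, because
$$\ov(\zeta(a),\zeta(b))^p \leq \int \zeta(a)^{p/2}\zeta(b)^{p/2} = \exp\bigl(-\|\beta(a)-\beta(b)\|^2/8\bigr) \; .$$
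Replacing $\beta$ by $\beta/n$, we get an almost invariant sequence.

Next, a countable amenable group $Q$ has $\Dp$ for every $p$: take $E = \ell^p(Q)$, $T = 1$ and for $\xi_n$ the normalized indicator functions of a F\o lner sequence. Elementary hyperbolic groups are amenable and $\Dp$ passes to subgroups by restriction. By Proposition \ref{prop.hyp}, all $H_i/H_{i-1}$ therefore have $\Dp$ when $p$ is close to $1$. We conclude by applying Proposition \ref{prop.ext} $k$ times.

2.\ Let $(\pi_n,E_n,\xi_n,T_n)$ witness $\Hp$ for $H$. By \eqref{eq.ov}, we have $\|\pi_n(h)\xi_n - \xi_n\| \geq 1/2$ for all $h$ outside a compact set that depends on $n$. Choose a Borel section $\theta : G/H \to G$ with relatively compact range. The cocycle $\theta(gw)^{-1} g \theta(w) \in H$ defines the induced representation $\Pi_n$ of $G$ on $\rL^p(G/H;E_n)$. Uniformly in $w$, this cocycle stays in a compact set when $g$ does, and tends to infinity when $g$ does. View $\xi_n$ as a constant function and put $\beta_n(g) = \Pi_n(g)\xi_n - \xi_n$. Then $\|\beta_n(g)\| \to 0$ uniformly on compact sets, while for every fixed $n$, we have $\|\beta_n(g)\| \geq 1/2$ outside a compact set.

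After passing to a subsequence, $\sum_n \|\beta_n(g)\|^p$ converges uniformly on compact sets. Then $(\beta_n)_n$ is a continuous proper cocycle with values in the $\ell^p$-direct sum $X$ of the spaces $\rL^p(G/H;E_n)$, which is uniformly convex. If $G$ is non-compact, the almost invariant vectors $\xi_n \in X$ lie at distance at least $1/4$ from the invariant vectors, so that $\TX$ fails.
\end{proof}

Now let $G$ be a connected Lie group with Lie algebra $\fg$. Fix a Levi subalgebra of $\fg$ and let $\fs$ be the sum of its simple ideals of real rank at least two. Denote by $R$ the closure of the connected normal subgroup of $G$ whose Lie algebra is the ideal generated by $\fs$.

\begin{theorem}\label{thm.lie}
Let $G$ be a connected Lie group and define $R$ as above.
\begin{enumerate}
\item The group $G/R$ acts properly on a uniformly convex space.
\item Every action of $G$ on a uniformly convex space has an $R$-fixed point.
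\item The group $G/R$ is compact if and only if $G$ has $\FX$ for all uniformly convex $X$, if and only if $G$ has $\TX$ for all uniformly convex $X$.
\end{enumerate}
In particular, $G$ acts properly on a uniformly convex space if and only if all its simple Levi factors have real rank at most one.
\end{theorem}

\begin{proof}
1.\ Replacing $G$ by $G/R$, we may assume that $\fs = 0$. Divide $G$ successively by its radical, by the center and by the compact factors. We get a quotient map $G \to S_1 \times \cdots \times S_k$, where the $S_i$ are center-free simple groups of rank one. Its kernel $H_0$ is amenable and hence has the Haagerup property. By \cite{Bo63}, there are cocompact lattices $\Gamma_i < S_i$, and these are hyperbolic groups. Let $H_i$ be the inverse image of $\Gamma_1 \times \cdots \times \Gamma_i$ and apply Theorem \ref{thm.ext}.

2.\ Let $S$ be a simply connected simple Lie group of real rank at least two. Its center $Z$ may be infinite. Let $\Lambda < S$ be the inverse image of a cocompact lattice in $S/Z$. Then $\Lambda$ has property (T) by \cite[Theorems 3.5.4 and 1.7.1]{BHV08}, so it has a finite generating set $\Lambda_0$ and finite abelianization. We claim that $\Lambda$ has $\FX$ for every uniformly convex $X$. We use the well known rescaling argument of Gromov and Schoen.

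Assume that $\Lambda$ acts on $X$ without fixed points, so that
$$\dis(v) = \Bigl(\sum_{g \in \Lambda_0} \|g \cdot v - v\|^2\Bigr)^{1/2}$$
never vanishes. Ekeland's variational principle gives $v_n \in X$ with $\dis(v) \geq \dis(v_n) - \|v-v_n\|/n$ for all $v$. Conjugate the action by $v \mapsto v_n + \dis(v_n) v$ and take an ultralimit. We get an action on a uniformly convex space $X'$ for which $\dis \geq 1$ and $\dis(0) = 1$. If $z \in Z$, also $z \cdot 0$ minimizes $\dis$. By strict convexity, the affine map $v \mapsto (g \cdot v - v)_{g \in \Lambda_0}$ takes the same value at $0$ and at $z \cdot 0$. This means that $z \cdot 0$ belongs to the space $X_0$ of vectors that are invariant under the linear part of the action. So the $Z$-fixed points in $X'/X_0$ form a non-empty closed $\Lambda$-invariant subspace. By \cite[Theorem B]{LS23}, the lattice $\Lambda/Z$ fixes a point in it. We find $v \in X'$ with $g \cdot v - v \in X_0$ for all $g \in \Lambda$. Then $g \mapsto g \cdot v - v$ is a homomorphism and hence zero. This contradicts $\dis(v) \geq 1$ and proves the claim.

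Let $G$ act on a uniformly convex space $X$. Since $\Lambda$ is cocompact in $S$, the claim implies that every simple factor of the connected subgroup with Lie algebra $\fs$ has bounded orbits. So this subgroup has bounded orbits, and it fixes the circumcenter $v$ of one of them. The Lie algebra $\fh$ of the stabilizer of $v$ contains $\fs$ and is thus an $\fs$-submodule of $\fg$.

We finish with Mautner's argument. Let $V \subset \fg$ be a non-trivial irreducible $\fs$-submodule. As $\fs$ has no compact factors, it is generated by elements that act on $V$ as $\R$-diagonalizable operators. So there are $A \in \fs$ and $0 \neq U \in V$ with $[A,U] = -U$. For all $r,t \in \R$, we get
$$\|\exp(rU) \cdot v - v\| = \|\exp(tA)\exp(rU)\exp(-tA) \cdot v - v\| = \|\exp(re^{-t}U) \cdot v - v\| \; .$$
Letting $t \to \infty$, we find that $U \in \fh$ and hence $V \subset \fh$. So $[\fs,\fg] \subset \fh$. Since $\fg$ is the sum of $[\fs,\fg]$ and the centralizer of $\fs$, the subalgebra generated by $[\fs,\fg]$ is an ideal. It contains $\fs$. Therefore $R$ fixes $v$.

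3.\ If $G/R$ is compact, the $G$-orbit of an $R$-fixed point is bounded and $G$ fixes its circumcenter. Property $\FX$ implies $\TX$ by \cite[Theorem 1.3]{BFGM07}. If $G/R$ is non-compact, the proof of 1 and Theorem \ref{thm.ext} provide a uniformly convex $X$ for which $G/R$, and hence $G$, fails $\TX$.

The final statement follows from 1 and 2, because $R$ is non-compact when $\fs \neq 0$.
\end{proof}

\section*{Stability under extensions}

To prove Proposition \ref{prop.ext}, we construct a uniformly convex seminorm on $\C[G]$ for which the translations are uniformly bounded up to an additive error $\delta \|x\|_1$. The first lemma replaces such an error by a small multiple of an invariant uniformly convex seminorm. It is essential that the modulus does not depend on $L$ or $\delta$.

\begin{lemma}\label{lem.interp}
Let $\pi$ be a representation of $G$ on a space $E$ with modulus $\mu$. Let $\xi \in E$ with $\|\xi\| \leq 1$ and let $L,\delta > 0$. There is an equivalent invariant norm $|\cdot|$ on $E$, with $|\xi| \leq 1$ and with a modulus that depends only on $\mu$, such that the following holds. If $P_1,P_2$ are seminorms on $\C[G]$ satisfying
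$$P_1(x),P_2(x) \leq L \|\pi(x)\xi\| \quad\text{and}\quad P_1(x) \leq P_2(x) + \delta\|x\|_1$$
for all $x$, then $P_1(x) \leq P_2(x) + \sqrt{2L\delta} \, |\pi(x)\xi|$ for all $x$.
\end{lemma}

\begin{proof}
Put $M = \max(1,2L/\delta)$ and
$$\|v\|' = \inf \bigl\{ \|x\|_1 + M \|v - \pi(x)\xi\| \bigm| x \in \C[G] \bigr\} \; .$$
This is an invariant norm on $E$ with $\|v\| \leq \|v\|' \leq M\|v\|$ and $\|\xi\|' \leq 1$. Let $|\cdot|$ be the complex interpolation norm with parameter $1/2$ between $\|\cdot\|$ and $\|\cdot\|'$.

Let $u$ be a linear functional on $\C[G]$ that is dominated by $P_1$. By the Hahn--Banach theorem, $u = u_1 + u_2$, where $u_1$ is dominated by $P_2$ and $u_2$ by $\delta\|\cdot\|_1$. Then $u_2 = u - u_1$ is also dominated by $2L\|\pi(\cdot)\xi\|$. So $u_2(x) = w(\pi(x)\xi)$ for some $w \in E^*$ of norm at most $2L$. For all $v$ and $x$, the absolute value of $w(v)$ is at most $\delta\|x\|_1 + 2L\|v-\pi(x)\xi\|$. Hence $w$ has norm at most $\delta$ with respect to $\|\cdot\|'$. By interpolation, it has norm at most $\sqrt{2L\delta}$ with respect to $|\cdot|$. Taking the supremum over $u$, the lemma follows.
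\end{proof}

The second lemma produces the additive estimates. Fix $1<p<\infty$ and $K \geq 1$. A \emph{system} on a set $A$ is a finite family of maps $\omega_i : A \to \rL^p(\Omega_i)$, $i \in \mathcal{I}$, with $1 \leq \|\omega_i(a)\| \leq K$. We write
$$\omega(a) = \bigl(|\mathcal{I}|^{-1/p}\omega_i(a)\bigr)_{i \in \mathcal{I}} \in \rL^p(\Omega) \quad\text{with}\quad \Omega = \textstyle\bigsqcup_i \Omega_i \; .$$
Two systems $\omega,\omega'$ with the same index set are \emph{$\eta$-alike} if for every pair $a,b \in A$, all but at most $\eta|\mathcal{I}|$ of the indices satisfy one of the following conditions.
\begin{itemize}
\item[(near)] Both $\|\omega_i(a)-\omega_i(b)\|$ and $\|\omega'_i(a)-\omega'_i(b)\|$ are at most $\eta$.
\item[(far)] Both $\ov(\omega_i(a),\omega_i(b))$ and $\ov(\omega'_i(a),\omega'_i(b))$ are at most $\eta$.
\end{itemize}
For a map $y : A \to Y$, we denote by $\omega \otimes y$ the map $a \mapsto \omega(a) \otimes y(a) \in \rL^p(\Omega;Y)$.

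\begin{lemma}\label{lem.alike}
Let $Y$ be uniformly convex and $\delta > 0$. If $\eta > 0$ is small enough in terms of $p,K,Y,\delta$, then all $\eta$-alike systems $\omega,\omega'$ on a set $A$ and all maps $y : A \to Y$ bounded by $K$ satisfy
$$\|(\omega \otimes y)(x)\| \leq K\|(\omega' \otimes y)(x)\| + \delta\|x\|_1 \quad\text{for all}\;\; x \in \C[A] \; .$$
\end{lemma}

\begin{proof}
Write $\varphi = \omega \otimes y$ and $\varphi' = \omega' \otimes y$. We first reduce to small supports by Maurey's sampling method. Let $\|x\|_1 = 1$. Choose independent points $a_1,a_2,\ldots$ with distribution $|x|$ and put
$$x_k = 2^{-k}\sum_{j=1}^{2^k} \frac{x(a_j)}{|x(a_j)|} \, \delta_{a_j} \; .$$
The random vector $Z_k = \varphi'(x_k) - \varphi'(x)$ has mean zero. Let $c_k$ be its $\rL^2$-norm, so that $c_0 \leq 2K^2$. The vector $Z_{k+1}$ is the average of two independent copies of $Z_k$, and by Jensen's inequality their difference has $\rL^2$-norm at least $c_k$. Uniform convexity gives $c_{k+1} \leq \lambda c_k$, where $\lambda < 1$ depends only on $p$ and $Y$. Fix $k$ with $2K^3\lambda^k \leq \delta/2$ and put $n = 2^k$. We have $\|\varphi(x)\| \leq \mathbb{E}\|\varphi(x_k)\|$ and $\mathbb{E}\|\varphi'(x_k)\| \leq \|\varphi'(x)\| + c_k$. So it suffices to prove that
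$$\|\varphi(x)\| \leq K\|\varphi'(x)\| + \delta/2$$
whenever $\|x\|_1 \leq 1$ and the support $A_0$ of $x$ has at most $n$ points.

Assume that $\eta < 1/(3n)$. Call an index $i$ good if every pair in $A_0$ satisfies (near) or (far). At most $n^2\eta|\mathcal{I}|$ indices are not good. Fix a good $i$. Then (near) is an equivalence relation on $A_0$, because by \eqref{eq.ov}, two of the functions $\omega_i(a)$ at distance at most $2\eta$ have overlap at least $1-2\eta > \eta$. Let $A_1,\ldots,A_r$ be the classes, choose $b_l \in A_l$ and put
$$y_l = \sum_{a \in A_l} x(a)y(a) \quad , \quad t = \Bigl(\sum_l \|y_l\|^p\Bigr)^{1/p} \leq K \; .$$
Partition $\Omega_i$ into sets $U_l$ such that on $U_l$, the largest of $|\omega_i(b_1)|,\ldots,|\omega_i(b_r)|$ is $|\omega_i(b_l)|$. The functions $f_l = 1_{U_l}\omega_i(b_l)$ have disjoint supports and $\|f_l - \omega_i(b_l)\| \leq (r-1)\eta$. So $\|f_l - \omega_i(a)\| \leq n\eta$ for all $a \in A_l$, and $1-n\eta \leq \|f_l\| \leq K$. It follows that $(\omega_i \otimes y)(x)$ lies within distance $nK\eta$ of $\sum_l f_l \otimes y_l$, and hence
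$$t - 2nK\eta \leq \|(\omega_i \otimes y)(x)\| \leq Kt + nK\eta \; .$$
The same holds for $\omega_i'$, with the same $t$. Taking the $\ell^p$-average over all indices, we get
$$\|\varphi(x)\| \leq K\|\varphi'(x)\| + 3nK^2\eta + K^2(n^2\eta)^{1/p} \; .$$
For small $\eta$, the error is at most $\delta/2$.
\end{proof}

We now glue data for $N$ along the quotient, in the way Dadarlat and Guentner \cite{DG03} glue coarse embeddings. We do this at many well separated scales at once. A given pair of points is then, at almost all scales, either very near or very far, and this dichotomy is translation invariant.

\begin{proof}[Proof of Proposition \ref{prop.ext}]
Write $Q = G/N$ and $\bar a = aN$. Choose a section $\sigma : Q \to G$ with $\sigma(e) = e$. Fix sequences that witness $\Hp$ for $N$ and $\Dp$ for $Q$. Let $\mu$ be a modulus for all their spaces and $K \geq 1$ a bound for all their vectors. A modulus is called \emph{controlled} if it depends only on $\mu,p,K$.

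Let $F \subset G$ be compact and $0 < \eps < 1$. It suffices to construct a separating $p$-datum for $G$ with a controlled modulus, whose vector has norm at most $K^2+1$ and is moved by at most $(2K+2)\eps$ by the elements of $F$.

Take a datum $(\rho,Y,y_0,T_Q)$ in the sequence for $Q$ such that $y(z) = \rho(z)y_0$ satisfies $\|y(\bar g) - y_0\| \leq \eps$ for all $g \in F$. Let $L_0$ be such that $\|y(x)\| \leq L_0\|x\|_p$ for all $x \in \C[Q]$. Put
$$L = 4K^3L_0 \quad , \quad \delta = \eps^2/(2L) \; ,$$
and let $\eta < \eps$ be given by Lemma \ref{lem.alike} for $Y$ and $\delta$.

{\it Step 1. Choice of the scales.} Fix an integer $J \geq 2/\eta$. Using property A, choose inductively finite sets $B_0 \subset \cdots \subset B_J \subset Q$, with $B_0$ containing the image of $F$, and non-negative unit vectors $\alpha^j_z \in \ell^p(Q)$, for $1 \leq j \leq J$ and $z \in Q$, such that
\begin{itemize}
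\item $\|\alpha^j_z - \alpha^j_{z'}\|_p \leq \eta/(4K)$ if $z^{-1}z' \in B_{j-1}$;
\item $\alpha^j_z$ and $\alpha^j_{z'}$ have disjoint supports if $z^{-1}z' \notin B_j$;
\item every $\alpha^j_z$ is supported in $zD$, for one finite set $D \subset Q$ containing $e$.
\end{itemize}
Put $\Sigma = \sigma(D)$, $L' = K^2|D|$ and $\delta' = 1/(2L')$. Let $\eta' < \eta/2$ be given by Lemma \ref{lem.alike} for the space $\C$ and $\delta'$. Fix an integer $I \geq 1/\eta'$. Choose inductively compact sets $F = C_0 \subset \cdots \subset C_I \subset G$ and data $(\pi_i,E_i,\xi_i,T_i)$, $1 \leq i \leq I$, in the sequence for $N$, such that the maps $\zeta_i = T_i\pi_i(\cdot)\xi_i$ satisfy, for $n,n' \in N$,
\begin{equation}\label{eq.scales}
\begin{aligned}
\|\zeta_i(n)-\zeta_i(n')\| &\leq \eta' &&\text{if}\;\; n^{-1}n' \in \Sigma^{-1}C_{i-1}\Sigma \; , \\
\ov(\zeta_i(n),\zeta_i(n')) &\leq \eta' &&\text{if}\;\; n^{-1}n' \in \Sigma^{-1}(G \setminus C_i)\Sigma \; .
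\end{aligned}
\end{equation}
Given $C_{i-1}$, almost invariance provides the $i$-th datum. Since that datum is separating, we can then find $C_i$.

{\it Step 2. A system on $G$.} For $a \in G$ and $z \in Q$, put $a_z = \sigma(z)^{-1} a \, \sigma(\bar a^{-1}z) \in N$. Define a system $\omega$, indexed by the pairs $(i,j)$, by
$$\omega_{ij}(a) = \bigl(\alpha^j_{\bar a}(z) \, \zeta_i(a_z)\bigr)_{z \in Q} \in \rL^p(Q \times \Omega_i) \; .$$
If $z$ lies in the supports of both $\alpha^j_{\bar a}$ and $\alpha^j_{\bar b}$, then $a_z^{-1}b_z \in \Sigma^{-1}a^{-1}b\,\Sigma$. So \eqref{eq.scales} gives
\begin{equation}\label{eq.nearfar}
\begin{aligned}
\|\omega_{ij}(a)-\omega_{ij}(b)\| &\leq \eta' + \eta/2 \leq \eta &&\text{if}\;\; a^{-1}b \in C_{i-1} \;\text{and}\; \bar a^{-1}\bar b \in B_{j-1} \; , \\
\ov(\omega_{ij}(a),\omega_{ij}(b)) &\leq 2\eta' \leq \eta &&\text{if}\;\; a^{-1}b \notin C_i \;\text{or}\; \bar a^{-1}\bar b \notin B_j \; .
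\end{aligned}
\end{equation}
For the first line, replace both weights by $\min(\alpha^j_{\bar a},\alpha^j_{\bar b})$, which changes each vector by at most $\eta/4$. For the second line, only the common support contributes, and there we bound both weights by their sum. The latter argument also shows that $\ov(\omega(a),\omega(b)) \to 0$ as $a^{-1}b \to \infty$.

For given $a,b$, the proportion of pairs $(i,j)$ that are not covered by \eqref{eq.nearfar} is at most $1/I+1/J \leq \eta$. The conditions in \eqref{eq.nearfar} only involve $a^{-1}b$. Hence, for every $g \in G$, the systems $a \mapsto \omega(ga)$ and $\omega$ are $\eta$-alike. Define $\Phi(a) = \omega(a) \otimes y(\bar a)$. Since $\rho(\bar g)$ is an isometry, Lemma \ref{lem.alike} gives
\begin{equation}\label{eq.approx}
\|\Phi(gx)\| \leq K\|\Phi(x)\| + \delta\|x\|_1 \quad\text{for all}\;\; g \in G \; , \; x \in \C[G] \; .
\end{equation}

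{\it Step 3. An estimate on one coset.} We construct a representation $\pi^2$ of $N$ on a space $E^2$ with a controlled modulus, and a vector $\xi^2$ of norm at most $1$, such that
\begin{equation}\label{eq.coset}
\|\omega(\sigma(z)x)\| \leq 4K^2\|\pi^2(x)\xi^2\| \quad\text{for all}\;\; z \in Q \; , \; x \in \C[N] \; .
\end{equation}
The point is that the constant does not involve $|D|$, which depends on $\delta$.

Let $\pi^0$ be the $\ell^p$-direct sum of $\pi_1,\ldots,\pi_I$, acting on $E^0$, and put $\xi^0 = (I^{-1/p}\xi_i)_i$. Fix $z \in Q$. On the coset $\sigma(z)N$, the weights $\alpha^j_{\bar a}$ do not vary. So by \eqref{eq.scales}, the systems $n \mapsto \omega_{ij}(\sigma(z)n)$ and $n \mapsto \zeta_i(n)$, both indexed by the pairs $(i,j)$, are $\eta'$-alike. By Lemma \ref{lem.alike}, the seminorms $P_1(x) = \|\omega(\sigma(z)x)\|$ and $P_2(x) = K\|\pi^0(x)\xi^0\|$ on $\C[N]$ satisfy $P_1 \leq P_2 + \delta'\|\cdot\|_1$.

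On $E^1 = \ell^p(D;E^0)$, define
$$\pi^1(n) = \bigoplus_{t \in D} \pi^0(\sigma(t)^{-1}n\sigma(t)) \quad , \quad \xi^1 = (K|D|)^{-1}(\xi^0)_{t \in D} \; .$$
Then $\|\xi^1\| \leq 1$. For $a = \sigma(z)n$ and $t \in D$, we have
$$a_{zt} = \bigl(\sigma(zt)^{-1}\sigma(z)\sigma(t)\bigr) \cdot \bigl(\sigma(t)^{-1}n\sigma(t)\bigr) \; ,$$
where the first factor belongs to $N$ and does not depend on $n$. As all weights are at most $1$, we get $P_1(x) \leq L'\|\pi^1(x)\xi^1\|$. Since $e \in D$, the same bound holds for $P_2$. Lemma \ref{lem.interp} provides a norm $|\cdot|$ on $E^1$, independent of $z$ and with a controlled modulus, such that $|\xi^1| \leq 1$ and
$$\|\omega(\sigma(z)x)\| \leq K\|\pi^0(x)\xi^0\| + |\pi^1(x)\xi^1| \; .$$
Let $E^2$ be the $\ell^p$-direct sum of $E^0$ and $(E^1,|\cdot|)$. Then $\pi^2 = \pi^0 \oplus \pi^1$ and $\xi^2 = (\xi^0/(2K),\xi^1/2)$ satisfy \eqref{eq.coset}.

{\it Step 4. The datum for $G$.} Induce $\pi^2$ to a representation $\Pi$ of $G$ on $\ell^p(Q;E^2)$. The vector $\xi = \delta_e \otimes \xi^2$ satisfies $\Pi(\sigma(z)n)\xi = \delta_z \otimes \pi^2(n)\xi^2$. Let $E$ be the closed linear span of $\Pi(G)\xi$. Write $x \in \C[G]$ as $\sum_z \sigma(z)x_z$ with $x_z \in \C[N]$, so that $\Phi(x) = \sum_z \omega(\sigma(z)x_z) \otimes y(z)$. Applying the domination of $y$ at every point of the underlying measure space, and then \eqref{eq.coset}, we find
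\begin{equation}\label{eq.dom}
\|\Phi(x)\| \leq L_0\Bigl(\sum_z \|\omega(\sigma(z)x_z)\|^p\Bigr)^{1/p} \leq 4K^2L_0\|\Pi(x)\xi\| \; .
\end{equation}
So there is a bounded operator $\Psi$ on $E$ with $\Psi(\Pi(x)\xi) = \Phi(x)$. By \eqref{eq.approx} and \eqref{eq.dom}, Lemma \ref{lem.interp} applies to the seminorms $\|\Phi(gx)\|$ and $K\|\Phi(x)\|$, with the constants $L$ and $\delta$. We get an equivalent invariant norm $|\cdot|$ on $E$, with a controlled modulus, such that $|\xi| \leq 1$ and
$$\|\Psi\Pi(g)v\| \leq K\|\Psi v\| + \eps|v| \quad\text{for all}\;\; g \in G \; , \; v \in E \; .$$
The equivalent norm $\|v\|_0 = (\|\Psi v\|^p + \eps^p|v|^p)^{1/p}$ has a controlled modulus, and $\|\Pi(g)v\|_0 \leq (K+2)\|v\|_0$. We finally equip $E$ with the invariant norm $\sup_g \|\Pi(g)v\|_0$. Its modulus is still controlled and $\Pi$ is still continuous.

For all $a \in G$ and $g \in F$, we have $\|\Pi(a)\xi\|_0 \leq K^2+1$ and, by the first line of \eqref{eq.nearfar},
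$$\|\Pi(ag)\xi - \Pi(a)\xi\|_0 \leq K\eta + K\eps + 2\eps \leq (2K+2)\eps \; .$$
The operator $T = (1 \otimes T_Q)\Psi$ is a contraction from $E$ to an $\rL^p$-space and maps $\Pi(a)\xi$ to $\zeta(a) = \omega(a) \otimes T_Q y(\bar a)$. We have $\|\zeta(a)\|_p \geq 1$ and $\ov(\zeta(a),\zeta(b)) \leq 2K\ov(\omega(a),\omega(b))$. So $(\Pi,E,\xi,T)$ is the required separating datum.
\end{proof}

\section*{Dominated representations of hyperbolic groups}

We prove Proposition \ref{prop.hyp} with an $\ell^p$-version of the analytic family of uniformly bounded representations that Pytlik and Szwarc \cite{PS86} constructed for free groups. As in \cite{Yu05}, a large exponent makes exponentially decaying errors summable. Uniformly bounded representations of hyperbolic groups on $\ell^p$ with proper cocycles, for $p$ close to $1$, were obtained by Gartland and Zheng \cite{GZ26}. Domination will come from analyticity in the parameter, an idea that is familiar from proofs of weak amenability, see \cite{Va93}.

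Let $Q$ be a non-elementary hyperbolic group. Write $(a|b)_y = \frac12(d(a,y)+d(b,y)-d(a,b))$. By \cite[Section 6]{NS16}, a suitable multiple $d$ of a Green metric on $Q$ is left invariant, quasi-isometric to a word metric, roughly geodesic and satisfies
\begin{equation}\label{eq.strong}
e^{-(a|b)_y} \leq e^{-(a|z)_y} + e^{-(z|b)_y} \quad\text{for all}\;\; a,b,y,z \in Q \; .
\end{equation}
Since $d$ is roughly geodesic, we can fix $c \geq 1$ such that any two points are joined by a \emph{path}, by which we mean a sequence $z_0,\ldots,z_n$ with $|d(z_i,z_j)-|i-j|| \leq c$. A path visits each point a bounded number of times. An \emph{edge} is an ordered pair $(z,y)$ with $d(z,y) \leq c+1$. Choose $\kappa$ such that balls of radius $r$ have $O(e^{\kappa r})$ elements. We prove $\Dp$ whenever the conjugate exponent $q$ of $p$ satisfies $q > \max(2,5\kappa)$. The constants implied by $\lesssim$ and $O(1)$ depend only on $Q,d,c,\kappa,p$.

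We need three facts. First, as in every roughly geodesic hyperbolic space, a path $\gamma$ from $a$ to $b$ satisfies
\begin{equation}\label{eq.path}
d(y,\gamma) \leq (a|b)_y + O(1) \quad\text{for all}\;\; y \in Q \; .
\end{equation}
Second, for every edge $(z,y)$ and all $a,b \in Q$, we have
\begin{equation}\label{eq.four}
|d(z,a)-d(y,a)-d(z,b)+d(y,b)| = 2\,|(a|z)_y - (b|z)_y| \lesssim e^{-(a|b)_y} \; .
\end{equation}
This follows from \eqref{eq.strong}, because $(a|z)_y$ and $(b|z)_y$ lie in $[0,c+1]$. Third, the operator
\begin{equation}\label{eq.kernel}
(\Theta\beta)(y) = \sum_{m \,:\, (e|y)_m \leq 3c+2} e^{-d(y,m)/5}\beta(m)
\end{equation}
is bounded on $\ell^q(Q)$. Indeed, consider the terms with $k \leq d(y,m) < k+1$. By \eqref{eq.path}, there are $O(1)$ of them for given $y$, and there are $O(e^{\kappa k})$ of them for given $m$. So they define an operator of norm $\lesssim e^{-k/5}e^{\kappa k/q}$, which is summable in $k$.

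Let $\cS = \{s \in \C \mid 0 < \re s \leq 1/2 \, , \, |\im s| \leq \re s\}$. For $s \in \cS$, $o \in Q$ and $u : Q \to \C$, define a function $\nabla_{s,o}u$ on the edges and a norm $\|u\|_{s,o} \in [0,\infty]$ by
\begin{align*}
(\nabla_{s,o}u)(z,y) &= u(z) - e^{-s(d(o,z)-d(o,y))}u(y) \; , \\
\|u\|_{s,o}^q &= |u(o)|^q + |s|^{1-q}\|\nabla_{s,o}u\|_q^q \; .
\end{align*}

\begin{lemma}\label{lem.base}
We have $\|u\|_\infty \lesssim \|u\|_{s,o}$ and $\|u\|_{s,o'} \lesssim \|u\|_{s,o}$ for all $s \in \cS$ and $o,o' \in Q$.
\end{lemma}

\begin{proof}
Assume that $\|u\|_{s,o} \leq 1$. Write $\nabla = \nabla_{s,o}$ and $h = d(o,\cdot)$, so that $\|\nabla u\|_q \leq |s|^{1/p}$. Along any path, telescoping gives
\begin{equation}\label{eq.tele}
u(z_k) = e^{-s(h(z_k)-h(z_0))}u(z_0) + \sum_{j=1}^k e^{-s(h(z_k)-h(z_j))}(\nabla u)(z_j,z_{j-1}) \; .
\end{equation}
Let $\gamma = (z_0,\ldots,z_n)$ be a path from $o$ to $o'$. Then $h(z_k)-h(z_j) = k-j+O(1)$. For $r \in \{1,p,q\}$, the sequence $(e^{-k\re s})_{k \geq 0}$ has $\ell^r$-norm $\lesssim |s|^{-1/r}$. The inequalities of H\"older and Young thus yield
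$$|u(o')| \lesssim 1 \quad\text{and}\quad \sum_{k=0}^n |u(z_k)|^q \lesssim |s|^{-1} \; .$$
In particular, the first statement holds.

Let $l \geq 0$ be an integer and $l \leq d(y,\gamma) < l+1$. Choose a point $z_k$ of $\gamma$ nearest to $y$ and a path $\gamma_y$ from $z_k$ to $y$. It has $l+O(1)$ edges and stays within distance $l+O(1)$ of $y$. Since $\re s \leq 1/2$, formula \eqref{eq.tele} applied to $\gamma_y$ gives
$$|u(y)|^q \lesssim e^{ql/2}(l+1)^q\Bigl(|u(z_k)|^q + \sum_{\text{edges of } \gamma_y}|\nabla u|^q\Bigr) \; .$$
For given $l$, each $z_k$ and each edge occurs for $O(e^{\kappa l})$ points $y$. Therefore,
$$\sum_{y \in Q} e^{-q\,d(y,\gamma)}|u(y)|^q \lesssim \sum_{l \geq 0}(l+1)^q e^{(\kappa-q/2)l}\bigl(|s|^{-1}+1\bigr) \lesssim |s|^{-1} \; .$$
On the other hand, \eqref{eq.four} and \eqref{eq.path} imply that
$$|(\nabla_{s,o'}u - \nabla u)(z,y)| \lesssim |s|\,e^{-d(y,\gamma)}|u(y)| \; .$$
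So $\|\nabla_{s,o'}u - \nabla u\|_q \lesssim |s|^{1-1/q} = |s|^{1/p}$, and the second statement follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.hyp}]
{\it Step 1. The dual norms.} For $s \in \cS$ and $x \in \C[Q]$, put
$$\|x\|_{(s)} = \sup\{|u(x)| \mid \|u\|_{s,e} \leq 1\} \; .$$
The function $y \mapsto u(gy)$ has $\|\cdot\|_{s,e}$-norm equal to $\|u\|_{s,g}$. So Lemma \ref{lem.base} gives
\begin{equation}\label{eq.dual}
\|\delta_y\|_{(s)} \lesssim 1 \quad\text{and}\quad \|gx\|_{(s)} \lesssim \|x\|_{(s)} \quad\text{for all}\;\; g,y \in Q \; .
\end{equation}
The function $s \mapsto \|x\|_{(s)}$ is upper semicontinuous, as one sees by taking pointwise limits of the uniformly bounded functions $u$ and using Fatou's lemma. The functions with $\|u\|_{s,e} < \infty$ form, isometrically, a subspace of an $\ell^q$-space. Its dual is a quotient of $\ell^p$. Hence $P = \|\cdot\|_{(s)}$ satisfies Clarkson's inequality in the form
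\begin{equation}\label{eq.clarkson}
P\Bigl(\frac{x+x'}{2}\Bigr)^q + P\Bigl(\frac{x-x'}{2}\Bigr)^q \leq \frac{P(x)^q+P(x')^q}{2} \; .
\end{equation}

{\it Step 2. Maps to $\ell^p$.} Fix $0 < \tau < 1/4$ and consider the trapezoid $\Delta = \{s \in \cS \mid \re s \geq \tau/2\}$. Let $\chi : [0,\infty) \to [0,1]$ be the $1$-Lipschitz function that equals $1$ on $[0,2c]$ and $0$ on $[2c+1,\infty)$. Write $|y| = d(e,y)$ and $w(y,m) = \chi((e|y)_m)$. For $s \in \Delta$, define the finitely supported vectors
$$v_s(y) = e^{-s|y|}\delta_* + \tau^{1/p}\sum_{m \in Q} e^{-s(|y|-|m|)}w(y,m)\,\delta_m \in \ell^p(Q \sqcup \{*\}) \; .$$
We claim that
\begin{equation}\label{eq.vs}
\|v_s(x)\|_p \lesssim \|x\|_{(s)} \quad\text{and}\quad \|v_\tau(y)\|_p \gtrsim 1 \; .
\end{equation}
Let $\|\beta\|_q \leq 1$ and $u(y) = \langle v_s(y),\beta \rangle$, using the bilinear pairing. Then $|u(e)| \lesssim 1$ and
$$(\nabla_{s,e}u)(z,y) = \tau^{1/p}\sum_m e^{-s(|z|-|m|)}\bigl(w(z,m)-w(y,m)\bigr)\beta(m) \; .$$
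Only points $m$ with $(e|y)_m \leq 3c+2$ contribute. For such $m$, both
$$|y|-|m| = d(y,m) - 2(e|y)_m \quad\text{and}\quad (e|m)_y = d(y,m)-(e|y)_m$$
equal $d(y,m)+O(1)$. So the exponential factor is bounded, and \eqref{eq.four} gives $|w(z,m)-w(y,m)| \lesssim e^{-d(y,m)}$. Since \eqref{eq.kernel} is bounded, $\|\nabla_{s,e}u\|_q \lesssim \tau^{1/p} \lesssim |s|^{1/p}$. Hence $\|u\|_{s,e} \lesssim 1$, which proves the first inequality in \eqref{eq.vs}. If $z_0,\ldots,z_n$ is a path from $e$ to $y$, then $w(y,z_j) = 1$ for all $j$. So
$$\|v_\tau(y)\|_p^p \gtrsim e^{-p\tau n} + \tau\sum_{j=0}^n e^{-p\tau j} \gtrsim 1 \; ,$$
which proves the second.

{\it Step 3. Improving the decay.} Both $\tau$ and $1/4$ lie in the interior of $\Delta$. By Runge's theorem, $(s-\tau)^{-1}$ can be approximated uniformly on $\partial\Delta$ by rational functions $f$ whose poles lie in $\{1/4,\infty\}$. Choose $f$ such that the complex measure
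$$d\nu(s) = \frac{1}{2\pi i}\Bigl(f(s) - \frac{1}{s-\tau}\Bigr)ds$$
on $\partial\Delta$ has total variation at most $\tau$. By the residue theorem,
$$\psi(t) := e^{-\tau t} + \int e^{-st}\,d\nu(s) = \operatorname*{Res}_{s=1/4} f(s)e^{-st}$$
is the product of a polynomial and $e^{-t/4}$. Put
$$v(y) = v_\tau(y) + \int v_s(y)\,d\nu(s) = \psi(|y|)\,\delta_* + \tau^{1/p}\sum_m \psi(|y|-|m|)\,w(y,m)\,\delta_m \; .$$
By \eqref{eq.dual} and \eqref{eq.vs}, the integral has norm $\lesssim \tau$. So $\|v(y)\|_p \gtrsim 1$ for all $y$, provided that $\tau$ is small enough. The function $y \mapsto \psi(|y|)$ belongs to $\ell^q(Q)$, and $|\psi(|y|-|m|)|\,w(y,m)$ is bounded by a multiple of the kernel of \eqref{eq.kernel}. By duality, there is a constant $L$, depending on $\tau$, such that $\|v(x)\|_p \leq L\|x\|_p$ for all $x \in \C[Q]$.

{\it Step 4. The data.} Define seminorms on $\C[Q]$ by
$$P_0(x)^q = \|x\|_{(\tau)}^q + \int \|x\|_{(s)}^q\,d|\nu|(s) \quad , \quad P_1(x)^q = \inf_{x' \in \C[Q]}\bigl(P_0(x-x')^q + L^q\|x'\|_p^q\bigr) \; .$$
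Inequality \eqref{eq.clarkson} is preserved by such sums, integrals and quotients, so it holds for $P_1$. By \eqref{eq.dual}, \eqref{eq.vs} and the choice of $L$, we have
$$P_1(gx) \lesssim P_1(x) \; , \quad P_1(\delta_y) \lesssim 1 \; , \quad \|v(x)\|_p \lesssim P_1(x) \leq L\|x\|_p \; ,$$
with implied constants that do not depend on $\tau$. Let $Y_\tau$ be the Hausdorff completion of $\C[Q]$ for the invariant seminorm $\sup_g P_1(gx)$. The spaces $Y_\tau$ have a common modulus. After multiplying $\delta_e$ and $v$ by constants independent of $\tau$, we obtain a dominated $p$-datum on $Y_\tau$ whose vector has norm $\lesssim 1$.

Finally, let $(z,y)$ be an edge. If $\|u\|_{\tau,e} \leq 1$, then $|u(z)-u(y)| \lesssim \tau^{1/p}+\tau$ by Lemma \ref{lem.base}. Therefore,
$$P_1(\delta_z-\delta_y) \leq P_0(\delta_z-\delta_y) \lesssim \tau^{1/p}+\tau^{1/q} \; .$$
The set of edges is left invariant and connects $Q$. So for every $g \in Q$, the norm of $\delta_g - \delta_e$ in $Y_\tau$ tends to zero as $\tau \to 0$. This proves $\Dp$.
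\end{proof}

\section*{Concluding remarks}

{\bf 1)\ } Haagerup, Knudby and de Laat \cite{HKL16} proved that a connected Lie group has the approximation property of Haagerup and Kraus exactly when its simple Levi factors have real rank at most one. By Theorem \ref{thm.lie}, for connected Lie groups this property is thus equivalent to the existence of a proper action on a uniformly convex space.

{\bf 2)\ } Theorem \ref{thm.lie} applies to $V \rtimes S$ whenever $S$ is a product of connected rank one simple groups and $V$ is a connected solvable Lie group. Examples are the Poincar\'e groups and the groups $\R^{4n+4} \rtimes \Sp(n,1)$. By restriction, all their lattices act properly on uniformly convex spaces. Moreover, the almost invariant vectors in the proof of Theorem \ref{thm.ext} lie at distance at least $1/4$ from the invariant vectors of every non-compact closed subgroup. So in these groups, no such subgroup has the relative property $\TX$ for all uniformly convex $X$.

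{\bf 3)\ } Among the countable groups covered by Theorem \ref{thm.ext} are the virtually poly-free groups, the iterated extensions of hyperbolic groups, and all semidirect products $A \rtimes Q$ with $A$ amenable and $Q$ hyperbolic. No assumption is made on the action of $Q$ on $A$.

{\bf 4)\ } In Proposition \ref{prop.ext}, property A of the quotient does not suffice. Indeed, $\SL(3,\Z)$ has property A, but by \cite{LS23} it has no proper action on a uniformly convex space. Taking $N$ trivial in Proposition \ref{prop.ext}, we also see that $\SL(3,\Z)$ fails $\Dp$ for every $p$.

\end{document}
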